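\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\nc}{\newcommand}
\nc{\ag}{\mathfrak{a}} \nc{\cg}{\mathfrak{c}} \nc{\ggo}{\mathfrak{g}}
\nc{\kg}{\mathfrak{k}} \nc{\mg}{\mathfrak{m}} \nc{\ngo}{\mathfrak{n}}
\nc{\pg}{\mathfrak{p}} \nc{\qg}{\mathfrak{q}} \nc{\rg}{\mathfrak{r}}
\nc{\sg}{\mathfrak{s}} \nc{\tg}{\mathfrak{t}}
\nc{\RR}{\mathbb{R}} \nc{\la}{\langle} \nc{\ra}{\rangle}
\nc{\unm}{\tfrac12} \nc{\unc}{\tfrac14}
\nc{\ad}{\operatorname{ad}} \nc{\Ad}{\operatorname{Ad}}
\nc{\Aut}{\operatorname{Aut}} \nc{\End}{\operatorname{End}}
\nc{\Isom}{\operatorname{Isom}} \nc{\Ric}{\operatorname{Ric}}
\nc{\Rm}{\operatorname{Rm}} \nc{\tr}{\operatorname{tr}}
\nc{\divg}{\operatorname{div}} \nc{\Span}{\operatorname{span}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
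\newtheorem*{maintheorem}{Theorem}
\newtheorem*{maincorollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Einstein manifolds with recurrent orbit space]{Negative Einstein manifolds with recurrent orbit space are standard}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
J. Lauret's theorem that Einstein solvmanifolds are standard has been extended, by B\"ohm--Lafuente and Martinez Wagner, to a splitting theorem for negative Einstein manifolds on which a connected group acts cocompactly. We remove the connectedness assumption and, for simply connected manifolds, we weaken compactness of the orbit space to recurrence. The identity component of the isometry group acts polarly, and its orbits are minimal Einstein solvmanifolds forming a harmonic family, which need not be a product. As a consequence, every complete negative Einstein manifold of finite volume is finitely covered by the product of a locally symmetric space and a manifold whose universal cover has discrete isometry group.
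\end{abstract}

\maketitle

\section{Introduction}\label{intro}

By Bochner's theorem, a compact Einstein manifold with negative scalar curvature has no continuous symmetries. Its universal cover may have many, and noncompact examples with a transitive isometry group are abundant. This leads to the following question.

\begin{quote}
What does a complete Einstein manifold with negative scalar curvature look like, if its quotient by the full isometry group is small?
\end{quote}

Throughout the paper, $(M,g)$ is connected and complete, and $\Ric(g)=-g$.

The first case to be understood was that of a {\it solvmanifold}, a simply connected solvable Lie group with a left invariant metric. It is called {\it standard} if the orthogonal complement of the derived algebra is abelian. J. Heber \cite{Hbr} developed the structure theory of standard Einstein solvmanifolds, and J. Lauret \cite{Lrt} proved that there are no others. C. B\"ohm and R. Lafuente \cite{BL2} extended Lauret's theorem to cocompact actions of connected groups with a single orbit type: the nilradical acts {\it polarly}, that is, the distribution orthogonal to its orbits is integrable. From this they deduced the Alekseevskii conjecture. In \cite{BL3} they conjectured that $M$ is the product of a homogeneous space and a compact manifold whenever a connected group of isometries acts properly and cocompactly, and they proved this for unimodular groups. M. Martinez Wagner \cite{MW} has recently settled the conjecture in full.

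All these results require the group to be connected and the orbit space to be compact. They do not apply, in general, to the universal cover of a compact Einstein manifold. Our purpose is to drop the first requirement and to weaken the second.

We call a closed group $G$ of isometries {\it corecurrent} if every positive, continuous, $G$-invariant superharmonic function on $M$ is constant. This is the analytic form of recurrence of Brownian motion modulo $G$. It holds if $M/G$ is compact. It also holds if $G$ contains the deck group of a normal covering onto a manifold of finite volume, or of at most quadratic volume growth (see \cite{Grg}). The condition passes to larger groups and lifts to the universal cover.

The orbits no longer split off in this generality, even if $M$ is contractible and $M/G$ is compact (Example \ref{example}). The correct model is as follows. Let $S$ be a simply connected Lie group with Lie algebra $\sg=\ag\oplus\ngo$, where $\ngo$ is a nilpotent ideal and $[\ag,\ag]=0$. Let $h=(h_b)$ be a smooth family of left invariant metrics on $S$, parametrized by a complete connected manifold $(B,g_B)$. Either $S$ or $B$ may be a point. Define an $\End(\sg)$-valued $1$-form $L$ on $B$ by $Xh=2h(L_X\cdot,\cdot)$. We say that the metric $h_b+g_B$ on $S\times B$ is {\it standard} if:
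\begin{itemize}
\item[(S1)] for every $b$ we have $\Ric(h_b)=-h_b$, $\ag\perp\ngo$, and $\ad A$ is symmetric for all $A\in\ag$;
\item[(S2)] each $L_X$ is a derivation of $\sg$, with $L_X\ag=0$ and $\tr(L_X\ad A)=0$ for all $A\in\ag$;
\item[(S3)] $\divg L=0$ and $\Ric_B(X,Y)=-g_B(X,Y)+\tr L_XL_Y$.
\end{itemize}
The equation $\divg L=0$ says that $h$ is a harmonic map into the symmetric space of inner products on $\sg$. Every standard metric is Einstein, and the leaves $S\times\{b\}$ are minimal and pairwise isometric (Proposition \ref{converse}).

\begin{maintheorem}
Suppose that $M/\Isom(M)$ is compact, or that $M$ is simply connected and $\Isom(M)$ is corecurrent. Then $M$ is isometric to some $S\times B$ with a standard metric, and the leaves $S\times\{b\}$ are the orbits of the identity component of $\Isom(M)$.
\end{maintheorem}

Nothing is assumed about the orbit types or the sectional curvature. If a connected group acts cocompactly, then $B$ is compact and $h$ is constant, which is the splitting of \cite{MW} (Remark \ref{known}). Some condition on the orbit space is necessary: the Riemannian Schwarzschild--anti-de Sitter metric on $\RR^2\times S^2$ has a compact isometry group of positive dimension. If $M$ is not simply connected and its orbit space is recurrent but noncompact, the theorem describes only its universal cover.

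\begin{maincorollary}
If $M$ has finite volume, then a finite cover of $M$ is a Riemannian product $M_1\times M_2$, where $M_1$ is locally symmetric of noncompact type and the universal cover of $M_2$ has discrete isometry group. Either factor may be a point.
\end{maincorollary}

This seems to be new even for compact $M$. It is a Riemannian counterpart of the theorem of A. Nadel \cite{Ndl} and S. Frankel \cite{Frn} on compact complex manifolds with ample canonical bundle. For closed aspherical manifolds, compare \cite{FW}.

The proof starts from the weights that \cite{Lrt} attaches to a nilpotent Lie algebra $\ngo$. B\"ohm and Lafuente \cite{BL1,BL2,BL3} used them to define a weighted volume $e^u$ of the orbits of $\ngo$, which satisfies $\Delta u\geq\tau$ for a constant $\tau=\tau(\ngo)>0$. Without compactness, this inequality is hard to use, because the gradient of $u$ is not controlled. Our main tool, developed in Section \ref{reg}, is the linear equation
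$$
\Delta\psi=2(\psi-u).
$$
With no hypothesis on the orbit space, it has a unique Lipschitz solution, and $|\nabla\psi|^2\leq\tau\leq\Delta\psi$. Thus $e^{-\psi}$ is a canonical positive superharmonic function. A by-product is a sharp form of Bochner's theorem: if $M$ has a nonzero Killing field, then the bottom of its spectrum is at least $\unc$ (Corollary \ref{gap}).

In Section \ref{eins} we apply this to the nilradical of a minimal parabolic subgroup. Recurrence forces $e^{-\psi}$ to be harmonic, which gives polarity. Two further differential inequalities show that the orbits are nilsolitons and that the remaining Killing fields are parallel modulo the nilradical. A Jacobi field argument then leads back to the full isometry group.

Several other ideas come from earlier work. The passage to a parabolic subgroup, the pairing of $u$ with the Bochner formula, and Propositions \ref{polar} and \ref{soliton} in the connected cocompact case go back to \cite{BL2}, with the triviality of the holonomy proved in \cite{MW}. The normality argument in Proposition \ref{parallel} has its origin in \cite{Hbr}, and the harmonic forms used there appear in \cite{MW}. Equations of type (S3) arose in J. Lott's work on the Ricci flow \cite{Ltt}. Lafuente and A. Thompson \cite{LT} derived a twisted version of them for a class of expanding solitons with nilpotent symmetry over closed manifolds, and constructed inhomogeneous solutions over surfaces together with their Einstein extensions. Example \ref{example} is of their kind.

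\section{A regularization of the orbit volume}\label{reg}

This section constructs the function $\psi$ and then proves three lemmas on corecurrent groups. We write $m=\dim M$ and $\Delta=\divg\nabla$, and we view elements of the Lie algebra of $\Isom(M)$ as Killing fields. For a function $f$ and a Killing field $U$ on any Riemannian manifold, the Bochner formulas read
\begin{gather*}
\unm\Delta|\nabla f|^2=|\nabla^2f|^2+\la\nabla f,\nabla\Delta f\ra+\Ric(\nabla f,\nabla f),\\
\unm\Delta|U|^2=|\nabla U|^2-\Ric(U,U).
\end{gather*}
Since $\nabla|U|^2=-2\nabla_UU$, we also have
\begin{equation}\label{hess}
\la\nabla f,\nabla|U|^2\ra=2\nabla^2f(U,U)\qquad\mbox{whenever } Uf\equiv0.
\end{equation}

The next lemma is well known (see \cite{Yau,CY}).

\begin{lemma}\label{max}
On a complete manifold with Ricci curvature bounded below, let $f$ be a continuous function with values in $[-\infty,\infty)$, smooth where it is finite. Let $a>0$ and $c\in\RR$.
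\begin{itemize}
\item[(i)] If $f$ is bounded above and $\Delta f\geq a(f-c)$ on $\{f>c\}$, then $f\leq c$.
\item[(ii)] If $\Delta f\geq af^2$ on $\{f>c\}$, then $f$ is bounded above.
\end{itemize}
\end{lemma}

\begin{proof}
By the Omori--Yau principle, any smooth function $\varphi$ which is bounded above has a sequence along which $\varphi\to\sup\varphi$, $|\nabla\varphi|\to0$ and $\limsup\Delta\varphi\leq0$. We take $\varphi=\theta\circ f$, with $\theta$ smooth, nondecreasing and constant near $-\infty$. The choice $\theta(t)=t$ for $t\geq c$ gives (i). For (ii), let $\theta(t)=-t^{-1/2}$ for $t\geq1$. Where $f$ is large we get $\Delta\varphi\geq f^{1/2}(\tfrac a2-3|\nabla\varphi|^2)$, so $f$ cannot tend to infinity along the sequence.
\end{proof}

\begin{definition}
Let $G$ be a group of isometries of $M$ and $\sigma>0$. Let $u:M\to[-\infty,\infty)$ be continuous, $G$-invariant, and smooth on $\Omega=\{u>-\infty\}\neq\emptyset$. We call $u$ {\it $\sigma$-admissible} for $G$ if
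$$
|\la\nabla f,\nabla u\ra|\leq\sigma|\nabla^2f|\quad\mbox{on }\Omega
$$
for every $G$-invariant $f\in C^\infty(M)$.
\end{definition}

\begin{proposition}\label{resolvent}
Let $u$ be $\sigma$-admissible. Then $u$ is locally integrable, and there is a unique Lipschitz function $\psi$ on $M$ such that $\Delta\psi=2(\psi-u)$ weakly. It satisfies $|\nabla\psi|\leq\sigma$. If $\Delta u\geq c$ on $\Omega$ for a constant $c$, then $\Delta\psi\geq c$.
\end{proposition}

\begin{proof}
Choose smooth functions $\theta_j$ with $0\leq\theta_j'\leq1$, $\theta_j(t)=t$ for $|t|\leq j$, and $\theta_j'(t)=0$ for $|t|\geq j+1$. Both $u_j=\theta_j\circ u$ and
$$
\psi_j=2\int_0^\infty e^{-2t}e^{t\Delta}u_j\,dt
$$
are smooth, bounded and $G$-invariant on $M$, and $\Delta\psi_j=2(\psi_j-u_j)$. As $\Ric\geq-g$, the heat semigroup satisfies $|\nabla e^{t\Delta}f|^2\leq(1-e^{-2t})^{-1}\sup f^2$ (see \cite[Theorem 4.7.2]{BGL}). Hence $\nabla\psi_j$ is bounded. The Bochner formula and admissibility give
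\begin{equation}\label{boch}
\begin{aligned}
\unm\Delta|\nabla\psi_j|^2&=|\nabla^2\psi_j|^2+|\nabla\psi_j|^2-2\la\nabla\psi_j,\nabla u_j\ra\\
&\geq(|\nabla^2\psi_j|-\sigma)^2+|\nabla\psi_j|^2-\sigma^2 .
\end{aligned}
\end{equation}
By Lemma \ref{max}, (i), $|\nabla\psi_j|\leq\sigma$ for all $j$.

For each $0\leq\eta\in C_c^\infty(M)$, the numbers $2\int\eta(\psi_j-u_j)=-\int\la\nabla\eta,\nabla\psi_j\ra$ are therefore bounded. Taking $\eta$ supported in $\Omega$, we see that the $\psi_j$ are locally uniformly bounded. So a subsequence converges locally uniformly to a $\sigma$-Lipschitz function $\psi$. For arbitrary $\eta$, it now follows that $\int\eta u_j$ is bounded. Since $u$ is locally bounded above, Fatou's lemma shows that $u\in L^1_{\rm loc}$. In particular, $\Omega$ has full measure. As $|u_j|\leq|u|$, the equation passes to the limit. By elliptic regularity the convergence is smooth on compact subsets of $\Omega$, so $\psi$ satisfies the inequality (\ref{boch}) there.

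The difference $\delta$ of two Lipschitz solutions is smooth and satisfies $\Delta\delta=2\delta$. Thus $\Delta|\nabla\delta|^2\geq2|\nabla\delta|^2$, and Lemma \ref{max}, (i) gives $\nabla\delta=0$. Hence $\delta=0$.

Finally, suppose that $\Delta u\geq c$ and put $f=\tfrac c2+u-\psi$. On $\Omega$ we have $\Delta\psi=c-2f$, and so $\Delta f\geq2f$ and $|\nabla^2\psi|\geq|2f-c|/\sqrt m$. The function $F=f+\unm|\nabla\psi|^2$, extended by $-\infty$ outside $\Omega$, is continuous and satisfies
$$
\Delta F\geq2f+(|\nabla^2\psi|-\sigma)^2-\sigma^2 .
$$
Since $F-f$ is bounded, the right hand side is at least $F^2/m$ where $F$ is large. By Lemma \ref{max}, (ii), $F$ and $f$ are bounded above. Part (i) of that lemma gives $f\leq0$, that is, $\Delta\psi\geq c$.
\end{proof}

We next collect what is needed from \cite{Lrt}. Let $\mu$ be the bracket of a nilpotent Lie algebra $\ngo$, and let $\pi$ denote the natural action of $\End(\ngo)$ on tensors. Thus $\pi(E)\mu=0$ exactly when $E$ is a derivation. The Ricci operator $R$ of an inner product on $\ngo$ is determined by (see \cite[Section 3]{Lrt})
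\begin{equation}\label{moment}
\tr RE=\unc\la\pi(E)\mu,\mu\ra,\qquad E\in\End(\ngo).
\end{equation}

\begin{lemma}[Lauret]\label{weights}
A nilpotent Lie algebra $\ngo\neq0$ has a basis $e_1,\dots,e_n$ and weights $0<a_1\leq\dots\leq a_n$ with the following properties, where $a_0=0$, $J=\{i:a_i>a_{i-1}\}$ and $\ngo_i=\Span\{e_i,\dots,e_n\}$.
\begin{itemize}
\item[(i)] $\sum a_i=\sum a_i^2$. We denote this number by $\tau=\tau(\ngo)$.
\item[(ii)] $[e_i,e_j]\in\Span\{e_k:a_k\geq a_i+a_j\}$.
\item[(iii)] Every $x\in\Aut(\ngo)$ preserves $\ngo_i$ for $i\in J$, and
$$
\prod_{i\in J}\big|\det x|_{\ngo_i}\big|^{a_i-a_{i-1}}=|\det x|.
$$
\end{itemize}
\end{lemma}

\begin{proof}
If $\ngo$ is abelian, take all $a_i=1$, so that $\tau=\dim\ngo$. Otherwise, by \cite[Theorem 2.10]{Lrt}, there are a basis and a unique diagonal matrix $\beta$, with nondecreasing entries and trace $-1$, such that $\mu\in\mathcal S_\beta\cap W_\beta$ in the notation of that paper. Let the $a_i$ be the entries of $I+\beta/|\beta|^2$. They are positive by \cite[Lemma 2.17]{Lrt}. Part (i) follows from $\tr\beta=-1$, and (ii) restates $\mu\in W_\beta$.

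The first claim in (iii) is the inclusion $\Aut(\mu)\subset P_\beta$, proved right after \cite[Theorem 2.10]{Lrt}. The ratio of the two sides in the second claim is a homomorphism $\Aut(\ngo)\to\RR_{>0}$. Its differential $D\mapsto\tr(\beta D)/|\beta|^2$ vanishes by \cite[Proposition 2.12 and Lemma 2.15]{Lrt}. As $\Aut(\ngo)$ has finitely many components, the ratio is $1$.
\end{proof}

Now let $\ngo\neq0$ be a nilpotent Lie algebra of Killing fields on $M$, and $N$ the connected group it generates. Vectors tangent to the $N$-orbits are {\it vertical}, and those orthogonal to them are {\it horizontal}. The logarithm of the weighted volume of \cite{BL2,BL3} is
$$
u=\sum_{i\in J}(a_i-a_{i-1})\log|e_i\wedge\dots\wedge e_n|:\ M\longrightarrow[-\infty,\infty).
$$
It is continuous, and it is finite and smooth on the set $\Omega$ where the fields $e_i$ are independent. This set is not empty. Indeed, the isotropy groups of the connected nilpotent group $\overline N$ lie in its unique maximal compact subgroup, a central torus, and an effective torus action is free at some point.

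For $p\in\Omega$, let $U_n,\dots,U_1\in\ngo$ be obtained from $e_n,\dots,e_1$ by orthonormalizing at $p$, in this order. Let $\beta^+$ be the operator on $T_pM$ which multiplies $U_i(p)$ by $a_i$ and vanishes on horizontal vectors. Note that $|\beta^+|^2=\tau$. The following lemma is essentially contained in \cite{BL2,BL3}. We include a direct proof.

\begin{lemma}\label{volume}
\begin{itemize}
\item[(i)] $u(xp)=u(p)-\log\big|\det\Ad(x)|_\ngo\big|$ for every isometry $x$ normalizing $\ngo$. In particular, $u$ is $N$-invariant.
\item[(ii)] $\la\nabla f,\nabla u\ra=\la\nabla^2f,\beta^+\ra$ for every smooth $N$-invariant $f$. In particular, $u$ is $\sqrt\tau$-admissible for $N$.
\item[(iii)] $\Delta u\geq\tau$ on $\Omega$. If equality holds throughout, then the horizontal distribution is integrable, with totally geodesic leaves.
\end{itemize}
\end{lemma}

\begin{proof}
Part (i) follows from Lemma \ref{weights}, (iii). Put $g_{ij}=\la U_i,U_j\ra$. Up to a constant, $u=\sum a_i\log|U_i^\perp|$, where $U_i^\perp$ is the component of $U_i$ orthogonal to $U_{i+1},\dots,U_n$. Modulo terms of third order at $p$, we have $|U_i^\perp|^2=g_{ii}-\sum_{j>i}g_{ij}^2$. Thus $\nabla u=\unm\sum a_i\nabla g_{ii}$ at $p$, and (\ref{hess}) gives (ii). Also at $p$,
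\begin{equation}\label{lap}
\Delta u=\sum_ia_i\big(|\nabla U_i|^2-\Ric(U_i,U_i)\big)-\unm\sum_{i,j}\min(a_i,a_j)|\nabla g_{ij}|^2 .
\end{equation}

Let $\{X_\alpha\}$ be a horizontal orthonormal basis at $p$, and set $\ell_{\alpha ij}=\la\nabla_{X_\alpha}U_i,U_j\ra$. This equals $-\la\nabla_{U_j}U_i,X_\alpha\ra$, so it is symmetric in $i,j$, and $X_\alpha g_{ij}=2\ell_{\alpha ij}$. Let $\omega_i$ be the restriction of the $2$-form $\la\nabla U_i,\cdot\ra$ to horizontal vectors. Formula (\ref{lap}) is also valid intrinsically on the orbit $Np$, where $u$ is constant. Subtracting the two versions, we obtain
$$
\Delta u=\tau+\sum_ia_i|\omega_i|^2+\sum_{\alpha,i,j}|a_i-a_j|\,\ell_{\alpha ij}^2+\tr R\beta^+,
$$
where $R$ is the Ricci operator of the orbit. By (\ref{moment}) and Lemma \ref{weights}, (ii),
$$
\tr R\beta^+=\unc\sum_{i,j,k}(a_k-a_i-a_j)\la[U_i,U_j],U_k\ra^2\geq0 .
$$
So $\Delta u\geq\tau$, and equality forces all $\omega_i=0$. In that case $\la\nabla_XY,U_i\ra=-\omega_i(X,Y)=0$ for horizontal fields $X,Y$.
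\end{proof}

Combining these facts gives the main result of the section.

\begin{theorem}\label{psi}
For every nilpotent Lie algebra $\ngo\neq0$ of Killing fields on $M$, there is a Lipschitz function $\psi$ such that
$$
|\nabla\psi|^2\leq\tau\leq\Delta\psi=2(\psi-u),
$$
and $\psi(xp)=\psi(p)-\log\big|\det\Ad(x)|_\ngo\big|$ for every isometry $x$ normalizing $\ngo$. The function $e^{-\psi}$ is superharmonic and nonconstant.
\end{theorem}

\begin{proof}
Apply Proposition \ref{resolvent} and Lemma \ref{volume}. The transformation law passes from $u$ to $\psi$ by uniqueness. Finally, $\Delta e^{-\psi}=e^{-\psi}(|\nabla\psi|^2-\Delta\psi)\leq0$ weakly, and $\psi$ is not constant because $\tau>0$.
\end{proof}

\begin{corollary}\label{gap}
Let $\ngo\neq0$ be a nilpotent Lie algebra of Killing fields on the universal cover of $M$, normalized by $\pi_1(M)$. Then the bottom of the spectrum of $M$ satisfies $\lambda_0(M)\geq\tau(\ngo)/4$. In particular, $\lambda_0(M)\geq\unc$ if $M$ has a nonzero Killing field.
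\end{corollary}

\begin{proof}
The field $\nabla\psi$ descends to a field $Z$ on $M$ with $|Z|^2\leq\tau\leq\divg Z$. For $\eta\in C_c^\infty(M)$ we get $\tau\|\eta\|_2^2\leq-2\int\eta\la\nabla\eta,Z\ra\leq2\sqrt\tau\,\|\eta\|_2\|\nabla\eta\|_2$.
\end{proof}

Equality holds for real hyperbolic space with $\ngo=\RR^{m-1}$.

In the remaining lemmas, $G$ is a closed corecurrent subgroup of $\Isom(M)$.

\begin{lemma}\label{subgroup}
A closed subgroup $Q\subset G$ with $G/Q$ compact is corecurrent.
\end{lemma}

\begin{proof}
Let $f>0$ be continuous, $Q$-invariant and superharmonic. By compactness of $Q\backslash G$, the function $p\mapsto\min_{x\in G}f(xp)$ is well defined and continuous. It is positive, superharmonic and $G$-invariant, hence constant. So $f$ attains its infimum and is constant.
\end{proof}

\begin{lemma}\label{dual}
Let $f>0$ be continuous and superharmonic, with $f(xp)=|\det\Ad(x)|f(p)$ for all $x\in G$, where $\Ad$ is the adjoint representation of $G$. Then $f$ is harmonic.
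\end{lemma}

\begin{proof}
Suppose that the measure $\nu=-\Delta f$ is not zero. Then $M$ has a minimal positive Green operator $\mathcal G$. It is symmetric, it commutes with isometries, and $\mathcal G\nu\leq f$ by the Riesz decomposition. Choose $0\leq\eta\in C_c^\infty(M)$ with $\int\eta\,d\nu>0$. For a left Haar measure $dx$, put
$$
\bar\eta(p)=\int_G\eta(x^{-1}p)\,dx=\int_G\eta(xp)\,|\det\Ad(x)|\,dx .
$$
This function is smooth and $G$-invariant. It is bounded, as it vanishes off $G\cdot\operatorname{supp}\eta$. Since $x^*\nu=|\det\Ad(x)|\,\nu$, we have
$$
\int\eta\,\mathcal G\bar\eta\,d\nu=\int_G\int_M\eta(p)\,\mathcal G\eta(x^{-1}p)\,d\nu(p)\,dx=\int\bar\eta\,\mathcal G\eta\,d\nu\leq\sup\bar\eta\int_M\eta f<\infty .
$$
Thus $\mathcal G\bar\eta$ is finite somewhere, and so everywhere by Harnack's inequality. It is a positive $G$-invariant function with Laplacian $-\bar\eta\not\equiv0$, which contradicts corecurrence.
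\end{proof}

\begin{lemma}\label{liouville}
Let $v\in C^\infty(M)$ be $\sigma$-admissible for $G$. If $\Delta v\geq\delta$ on $\{v\geq c\}$ for some constants $c$ and $\delta>0$, then $v$ is bounded above.
\end{lemma}

\begin{proof}
Replace $v$ by $\theta\circ v$, where $\theta$ is smooth and convex, vanishes on $(-\infty,c]$, and has slope $1$ on $[c+1,\infty)$. Then $v$ is still admissible, $\Delta v\geq0$ everywhere, and $\Delta v\geq\delta$ on $\{v\geq1\}$. Proposition \ref{resolvent} gives a smooth $G$-invariant function $\psi$ with $|\nabla\psi|\leq\sigma$ and $\Delta\psi=2z\geq0$, where $z=\psi-v$. For $\xi=\psi+e^{-z}$ we compute
\begin{align*}
\Delta\xi&=2z(1-e^{-z})+e^{-z}\Delta v+e^{-z}|\nabla z|^2,\\
|\nabla\xi|^2&\leq2\sigma^2+2e^{-z}|\nabla z|^2 .
\end{align*}
Where $\xi\geq3$, either $z\geq1$, or $z\leq1$ and $v\geq1$. In both cases the first two terms of $\Delta\xi$ add up to at least $\min(1,\delta/e)$. So $\Delta\xi>\varepsilon|\nabla\xi|^2$ on $\{\xi\geq3\}$ for some $\varepsilon>0$. It follows that $\min(e^{-\varepsilon\xi},e^{-3\varepsilon})$ is superharmonic, hence constant. If $\xi>3$ somewhere, then $\xi$ is constant, contrary to $\Delta\xi>0$. Therefore $v\leq\xi\leq3$.
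\end{proof}

\section{Einstein manifolds with recurrent orbit space}\label{eins}

We begin with the curvature of the metrics that will appear. Let $N$ be a simply connected nilpotent Lie group of dimension $n$, and let $h=(h_x)$ be a family of left invariant metrics on $N$ parametrized by a Riemannian manifold $(P,g_P)$. Put $L=\unm h^{-1}dh$ and $w=\unm\log\det h$, so that $Xw=\tr L_X$. Let $R$ be the Ricci operator of $h_x$. For the metric $h_x+g_P$ on $N\times P$, O'Neill's formulas \cite[9.36]{Bss} become
\begin{equation}\label{ricci}
\begin{aligned}
\Ric(U,U')&=h\big((R-\divg L-L_{\nabla w})U,U'\big),\\
\Ric(X,Y)&=\Ric_P(X,Y)-\tr L_XL_Y-\nabla_P^2w(X,Y),\\
\Ric(X,U)&=\tr(L_X\ad U),
\end{aligned}
\end{equation}
for $U,U'\in\ngo$ and $X,Y\in TP$. A function $f$ on $P$, viewed on $N\times P$, has
\begin{equation}\label{basic}
\nabla^2f=L_{\nabla f}\oplus\nabla_P^2f,\qquad\Delta f=\Delta_Pf+\la\nabla w,\nabla f\ra .
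\end{equation}
If $T$ is a fixed tensor on $\ngo$, then its $h_x$-norm is a function on $P$. Differentiating, with $\{X_\alpha\}$ an orthonormal frame of $P$, we get
\begin{equation}\label{norm}
\begin{aligned}
X|T|^2&=2\la\pi(L_X)T,T\ra,\\
\Delta_P|T|^2&=4\sum_\alpha|\pi(L_{X_\alpha})T|^2+2\la\pi(\divg L)T,T\ra .
\end{aligned}
\end{equation}

\begin{proposition}\label{converse}
A standard metric $g$ on $S\times B$ satisfies $\Ric(g)=-g$, and the leaves $S\times\{b\}$ are minimal and pairwise isometric.
\end{proposition}

\begin{proof}
Along a curve $b(t)$, the solution of $k'=-L_{b'}k$, $k(0)=I$, is an isometry from $h_{b(0)}$ to $h_{b(t)}$. It is an automorphism by (S2), so the leaves are isometric.

Also by (S2), the inner product on $\ag$ does not depend on $b$, and $L_X$ commutes with $\ad\ag$. So $g$ has the above form, with $P=\ag\times B$ and $L_A=-\ad A$ for $A\in\ag$. Define $H\in\ag$ by $\la H,A\ra=\tr\ad A$. Applied to a single leaf, (\ref{ricci}) and (S1) give $R+I=\ad H|_\ngo$ and $\la A,A'\ra=\tr(\ad A\ad A')$. For $X\in TB$ we thus have
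$$
\tr L_X=\tr(L_X\ad H)-\tr RL_X=0,
$$
by (S2) and (\ref{moment}). Hence the leaves are minimal and $\nabla w=-H$ is parallel. Moreover $\tr(E\ad U)=0$ for any derivation $E$ of $\ngo$, since $E$ preserves the descending central series and $\ad U$ shifts it. Substituting all this and (S3) into (\ref{ricci}) gives $\Ric(g)=-g$.
\end{proof}

From now on, $G$ is a closed subgroup of $\Isom(M)$, with identity component $G_0$ and Lie algebra $\ggo$. We assume that $M/G$ is compact, or that $M$ is simply connected and $G$ is corecurrent.

Let $\rg$ be the radical of $\ggo$, and let $\qg\subset\ggo$ be the preimage of a minimal parabolic subalgebra of $\ggo/\rg$. (This subalgebra contains all compact simple factors.) Minimal parabolic subalgebras are self-normalizing and form a single compact orbit of the inner automorphism group (see \cite[Chapter VII]{Knp}). So the normalizer $Q$ of $\qg$ in $G$ has Lie algebra $\qg$, and $G/Q$ is compact. By Lemma \ref{subgroup}, $Q$ is corecurrent. Let $\ngo$ be the nilradical of $\qg$, and $N$ the corresponding connected subgroup, which is closed and normal in $Q$.

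\begin{lemma}\label{group}
The group $Q$ preserves an inner product on $\qg/\ngo$. The group $N$ is simply connected and acts freely on $M$.
\end{lemma}

\begin{proof}
Let $\rg'$ be the radical of $\qg$. Then $\qg/\ngo$ is the sum of its center $\rg'/\ngo$ and a compact semisimple ideal. On the latter we use minus the Killing form. Let $\lambda_i:\rg'\to\mathbb C$ be the weights of the adjoint representation of $\rg'$. Their common kernel is $\ngo$ and automorphisms permute them, so $\sum|\lambda_i|^2$ is an invariant inner product on $\rg'/\ngo$.

The maximal compact subgroup of $N$ is a torus, normal in $Q$. Let $\tg$ be its Lie algebra. As $Q$ preserves a lattice in $\tg$, it acts on $\tg$ with determinant $\pm1$. If $\tg\neq0$, Theorem \ref{psi} applied to $\tg$ yields a nonconstant positive $Q$-invariant superharmonic function. Hence $\tg=0$. So $N$ is simply connected and has no nontrivial compact subgroups.
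\end{proof}

In particular, $|\det\Ad(x)|=\big|\det\Ad(x)|_\ngo\big|$ for the adjoint representation of $Q$, and $P=M/N$ is a complete Riemannian manifold. If $\ngo=0$, the next two propositions are trivial, with $P=M$, $L=0$ and $w=0$.

\begin{proposition}\label{polar}
$M$ is $N$-equivariantly isometric to $N\times P$ with a metric of the form $h_x+g_P$.
\end{proposition}

\begin{proof}
Let $u$ and $\psi$ be the functions attached to $\ngo$ in Theorem \ref{psi}. Both are smooth, since $N$ acts freely. By Lemma \ref{dual}, applied to $Q$, the function $e^{-\psi}$ is harmonic. Therefore $|\nabla\psi|^2=\tau=\Delta\psi$ and $u=\psi-\tau/2$. By Lemma \ref{volume}, (iii), the horizontal distribution is a flat connection on the principal bundle $M\to P$. It remains to show that its holonomy is trivial. This is clear if $M$ is simply connected, so we assume that $M/G$, and hence $M/Q$, is compact.

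The Bochner formula gives $|\nabla^2u|^2=\tau=|\beta^+|^2$, and Lemma \ref{volume}, (ii) gives $\la\nabla^2u,\beta^+\ra=\tau$. Hence $\nabla^2u=\beta^+$. The flow $\Phi_t$ of $\nabla u$ thus maps each horizontal leaf isometrically onto itself, and it commutes with $N$. By (\ref{hess}),
\begin{equation}\label{growth}
|U|(\Phi_tp)\geq e^{a_1t}|U|(p),\qquad U\in\ngo,\quad t\geq0 .
\end{equation}
Suppose that $p$ and $\exp(U)p$ lie on the same leaf. Then the distance from $\Phi_tp$ to $\exp(U)\Phi_tp$ is bounded in $t$. Choose $x_t\in Q$ such that $x_t\Phi_tp$ stays in a compact set. By properness, $\exp(\Ad(x_t)U)$ stays in a compact subset of $N$, so $\Ad(x_t)U$ is bounded. Hence $|U|(\Phi_tp)=|\Ad(x_t)U|(x_t\Phi_tp)$ is bounded, and $U=0$ by (\ref{growth}).
\end{proof}

\begin{proposition}\label{soliton}
The field $\nabla w$ is parallel on $P$, each $L_X$ is a derivation of $\ngo$, and
\begin{equation}\label{HE}
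\divg L=0,\qquad\Ric_P(X,Y)=-\la X,Y\ra+\tr L_XL_Y .
\end{equation}
Moreover, $L_{\nabla w}=R+I$ is constant on $P$ and commutes with every $L_X$.
\end{proposition}

\begin{proof}
By (\ref{ricci}), $\divg L+L_{\nabla w}=R+I$. Taking traces, we get $\Delta w=\tr R+n$ and
$$
\Theta:=|\nabla w|^2-\Delta w=-\tr\divg L .
$$
Since $\tr R=-\unc|\mu|^2$, formulas (\ref{moment}), (\ref{basic}) and (\ref{norm}) give $X\tr R=-2\tr RL_X$ and
$$
-\unm\Delta\tr R=\unm\sum_\alpha|\pi(L_{X_\alpha})\mu|^2+|R|^2+\tr R .
$$
The Bochner formula on $M$ gives
$$
\unm\Delta|\nabla w|^2=|\nabla_P^2w|^2+|L_{\nabla w}|^2-2\tr RL_{\nabla w}-|\nabla w|^2 .
$$
We add these and use $|\divg L|^2=|R-L_{\nabla w}|^2+2\tr R-2|\nabla w|^2+n$. The result is
\begin{equation}\label{theta}
\unm\Delta\Theta=\Theta+|\divg L|^2+|\nabla_P^2w|^2+\unm\sum_\alpha|\pi(L_{X_\alpha})\mu|^2 .
\end{equation}
The right hand side is at least $\Theta+\Theta^2/n$, so $\Theta\leq0$ by Lemma \ref{max}. This says that $e^{-w}$ is superharmonic. Now $w=\log|e_1\wedge\dots\wedge e_n|$ obeys the same transformation law as $u$, so $e^{-w}$ is harmonic by Lemma \ref{dual}. Thus $\Theta=0$ and every term in (\ref{theta}) vanishes. Together with (\ref{ricci}), this proves the first sentence and the identity $L_{\nabla w}=R+I$.

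Since $\pi(L_X)$ is symmetric and kills $\mu$, (\ref{moment}) gives $\tr R[L_X,E]=0$ for all $E$. Hence $[L_X,R]=0$. Along a curve in $P$, the solution of $k'=-Lk$, $k(0)=I$, consists of isometric automorphisms. So $R_t=kR_0k^{-1}$ and $R'=-[L,R]=0$.
\end{proof}

We identify $P$ with the leaf $\{e\}\times P$, and let $C$ be its stabilizer in $Q$. The group $Q$ permutes the horizontal leaves, and $N$ does so simply transitively. Hence $Q=C\ltimes N$, and the Lie algebra $\cg\simeq\qg/\ngo$ has an $\Ad(C)$-invariant inner product. Each $V\in\cg$ restricts to a Killing field $\bar V$ on $P$. Put $\rho(V)=\ad V|_\ngo$. For $c\in C$, the map $\Ad(c)$ is an isometry from $h_x$ to $h_{cx}$, and therefore
\begin{equation}\label{LV}
L_{\bar V}=-\unm\big(\rho(V)+\rho(V)^*\big),
\end{equation}
where the adjoint is taken with respect to $h_x$.

We call a fixed $E\in\End(\ngo)$ {\it central} if it is symmetric for every $h_x$ and commutes with every $L_X$. If $E_\lambda$ denote its eigenspaces, then $y_E=\unm\sum_\lambda\lambda\log\det(h|_{E_\lambda})$ satisfies
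\begin{equation}\label{yE}
Xy_E=\tr EL_X,\qquad\Delta_Py_E=\tr(E\divg L)=0 .
\end{equation}
For instance, $E=L_{\nabla w}=R+I$ is central, and $\nabla y_E=\nabla w$ because $\tr RL_X=0$.

\begin{proposition}\label{parallel}
For every $V\in\cg$, the operator $\rho(V)$ is normal, $E=L_{\bar V}$ is constant and central, and $\bar V=\nabla y_E$ is parallel on $P$.
\end{proposition}

\begin{proof}
Write $\rho=\rho(V)$. We first show that $|\bar V|^2$ and $|\rho|^2$ are bounded on $P$.

Both functions are constant along $\nabla w$. For the first, $\la\bar V,\nabla w\ra=-\tr\rho$ is constant, and the Killing equation gives $\nabla_{\nabla w}\bar V=0$. For the second, use (\ref{norm}) and the fact that $\Ad(C)$ commutes with the constant operator $R$. So $\Delta=\Delta_P$ on any function built from these.

For each of the two functions $f$, we split $\Delta f=s+q$ with $s\geq0$ and $|\nabla f|^2\leq fs$. If $f=|\bar V|^2$, then by (\ref{HE}) and the skew-symmetry of $\nabla\bar V$ we may take
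$$
s=2|\nabla\bar V|^2,\qquad q=2|\bar V|^2-2|L_{\bar V}|^2\geq2|\bar V|^2-2|\rho|^2 .
$$
If $f=|\rho|^2$, then (\ref{norm}) gives $Xf=2\la[L_X,\rho],\rho\ra$ and
\begin{equation}\label{rho}
\Delta|\rho|^2=4\sum_\alpha|[L_{X_\alpha},\rho]|^2 .
\end{equation}
Here $[L_{\bar V},\rho]=\unm[\rho,\rho^*]$ is orthogonal to $\rho$, so $\bar Vf=0$. We may thus take for $s$ the contribution to (\ref{rho}) of the directions orthogonal to $\bar V$, and
$$
q=|[\rho,\rho^*]|^2/|\bar V|^2 .
$$
At a zero of $\bar V$ we set $q=0$. There $[\rho,\rho^*]=0$ by (\ref{LV}).

Let $r(F)$ denote the spectral radius of an operator $F$. A normal nilpotent operator is zero. So, by homogeneity and compactness, there is $\kappa>0$ such that
$$
2\kappa\big(|[F,F^*]|+r(F)^2\big)\geq3|F|^2
$$
for all operators $F$ on an $n$-dimensional Euclidean space. Take an orthonormal basis $\{V_k\}$ of $\cg$, put $\rho_k=\rho(V_k)$, and consider
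$$
\Xi=1+\sum_k\big(|\bar V_k|^2+\kappa^2|\rho_k|^2\big).
$$
Viewed on $M$, this function is $Q$-invariant. By Cauchy--Schwarz, $|\nabla\Xi|^2/\Xi$ is at most the sum of the terms $s$ in $\Delta\Xi$. Hence $\Xi\,\Delta\log\Xi$ is at least the sum of the terms $q$. The arithmetic-geometric mean inequality now gives
\begin{align*}
\Xi\,\Delta\log\Xi&\geq\sum_k\big(|\bar V_k|^2-2|\rho_k|^2+2\kappa|[\rho_k,\rho_k^*]|\big)\\
&\geq\sum_k\big(|\bar V_k|^2+|\rho_k|^2-2\kappa\,r(\rho_k)^2\big).
\end{align*}
The numbers $r(\rho_k)$ do not depend on the point. So $\Delta\log\Xi$ has a positive lower bound where $\Xi$ is large. For a $Q$-invariant function $f$, formulas (\ref{hess}), (\ref{basic}) and (\ref{norm}) give
$$
\big|\la\nabla f,\nabla|\bar V|^2\ra\big|\leq2|\nabla^2f|\,|\bar V|^2,\qquad
\big|\la\nabla f,\nabla|\rho|^2\ra\big|\leq4|\nabla^2f|\,|\rho|^2 .
$$
Thus $\log\Xi$ is $4$-admissible for $Q$, and $\Xi$ is bounded by Lemma \ref{liouville}.

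Now $\sum|\rho_k|^2$ is bounded, subharmonic and $Q$-invariant, hence constant. By (\ref{rho}), $[L_X,\rho]=0$ for all $X$ and all $V\in\cg$. Taking $X=\bar V$ shows that $\rho$ is normal. Also $X(\rho^*)=2[\rho^*,L_X]=0$, so $E=L_{\bar V}$ is constant and central.

Put $c=|E|^2$ and $W=\nabla y_E$. We have
\begin{equation}\label{V}
\unm\Delta_P|\bar V|^2=|\nabla\bar V|^2+|\bar V|^2-c,
\end{equation}
so $|\bar V|^2\leq c$ by Lemma \ref{max}, (i). If $c=0$ we are done. Otherwise, (\ref{yE}) gives $|W|^2=\tr EL_W\leq\sqrt c\,|L_W|$, and the Bochner formula on $P$ yields
$$
\unm\Delta_P|W|^2\geq|L_W|^2-|W|^2\geq|W|^2(|W|^2-c)/c .
$$
As $\Ric_P\geq-g_P$, Lemma \ref{max} shows that $|W|^2\leq c$. But $\la\bar V,W\ra=\tr E^2=c$. Therefore $\bar V=W$ and $|\bar V|^2=c$, and (\ref{V}) gives $\nabla\bar V=0$.
\end{proof}

The theorem of the introduction can now be deduced.

\begin{theorem}\label{main}
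Let $G=\Isom(M)$. If $M/G$ is compact, or if $M$ is simply connected and $G$ is corecurrent, then $M$ is isometric to some $S\times B$ with a standard metric, and the $G_0$-orbits are the leaves $S\times\{b\}$.
\end{theorem}

\begin{proof}
Let $\ag$ be the space of vector fields on $P$ spanned by $\nabla w$ and the $\bar V$, $V\in\cg$. By Propositions \ref{soliton} and \ref{parallel}, each $A\in\ag$ is a parallel gradient field, $L_A$ is a constant central derivation, and
\begin{equation}\label{AX}
\la A,X\ra=\tr L_AL_X,\qquad X\in TP .
\end{equation}
Hence $P$ splits isometrically as $\ag\times B$, and $h_{(A,b)}=h_{(0,b)}(e^{L_A}\cdot,e^{L_A}\cdot)$. Let $A$ act on $N$ by the automorphism with differential $e^{-L_A}$, and on $P$ by translation. This is an isometry of $M=N\times P$. We obtain a free isometric action of $S=\ag\ltimes N$, with $\ad A|_\ngo=-L_A$. It identifies $M$ with $S\times B$, endowed with a metric of the form $h_b+g_B$.

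We apply (\ref{ricci}) to a single leaf, with base $\ag$. Since $\nabla w\in\ag$ and $R-L_{\nabla w}=-I$, and in view of (\ref{AX}), we get (S1). For $X\in TB$, the derivation $L_X$ of $\ngo$ commutes with $\ad\ag$, so its extension by zero on $\ag$ is a derivation of $\sg$. With (\ref{AX}), this is (S2). Condition (S3) is the restriction of (\ref{HE}) to $B$. So the metric is standard.

The $Q_0$-orbits lie in the $S$-orbits, and these lie in the $G_0$-orbits because $G$ is the full isometry group. It remains to show that every $Y\in\ggo$ is tangent to the $S$-orbits. By $N$-invariance, it is enough to check this at points $p$ of the leaf $P$.

An element of $\qg$ that projects into the positive Weyl chamber of $\ggo/\rg$ has only negative eigenvalues on $\ggo/\qg$. The ideal $\ngo$ projects into the nilradical of the minimal parabolic subalgebra, and so acts nilpotently on $\ggo/\qg$. By Lie's theorem, the $\cg$-component $V$ of our element has the same eigenvalues there. Thus $\ggo=\qg+\ggo^-$, where $\ggo^-$ consists of those $Y$ for which $e^{t\ad V}Y\to0$ as $t\to\infty$.

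The curve $\gamma(t)=\exp(-tV)p$ is an integral curve of the parallel field $-\bar V$ on the totally geodesic leaf $P$, hence a geodesic. Any $Y\in\ggo^-$ is a Jacobi field along $\gamma$, and
$$
|Y|(\gamma(t))=|e^{t\ad V}Y|(p)\longrightarrow0\qquad(t\to\infty).
$$
Its component tangent to $P$ is a Jacobi field of $P$. Since $\bar V$ is parallel, this component is an affine function of $t$ in a parallel frame, and so it vanishes. Therefore $Y(p)$ is tangent to the $N$-orbit, which finishes the proof.
\end{proof}

\begin{remark}\label{known}
If a connected group acts cocompactly, then $B=M/G_0$ is compact. By (\ref{norm}) and (S3), $\Delta_B|U|^2=4\sum|L_{X_\alpha}U|^2$ for $U\in\ngo$. So $L=0$ and $M$ is the Riemannian product of $S$ and $B$. This is \cite[Theorem A]{MW}.

To recover the theorem of \cite{Lrt} in its original form, take $G$ solvable and simply transitive, so that $Q=G$. By Proposition \ref{polar}, the orthogonal complement of $\ngo$ is the subalgebra $\cg\simeq\ggo/\ngo$, which is abelian. Some $V\in\cg$ equals $\nabla u$ at the identity. By (\ref{LV}), $\rho(V)$ has symmetric part $-\beta^+$ and is thus invertible. Hence $\ngo=[\ggo,\ggo]$.
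\end{remark}

The next result contains the corollary stated in the introduction. Recall that a manifold is {\it parabolic} if all its positive superharmonic functions are constant. Complete manifolds of finite volume are parabolic, and parabolic manifolds have $\lambda_0=0$ (see \cite{Grg}).

\begin{corollary}\label{finite}
If $M$ is parabolic, then its universal cover is a Riemannian product $X\times B$, where $X$ is a symmetric space of noncompact type or a point, and $\Isom(B)$ is discrete. If $M$ has finite volume, then it is finitely covered by a product $X/\Gamma_1\times B/\Gamma_2$.
\end{corollary}

\begin{proof}
Let $\Gamma=\pi_1(M)$ and $G=\Isom(\widetilde M)$. Since $\Gamma\subset G$, Theorem \ref{main} applies, and $\widetilde M=S\times B$. If the radical of $\ggo$ were nonzero, it would contain a nonzero characteristic abelian ideal of $\ggo$, and Corollary \ref{gap} would give $\lambda_0(M)>0$. So $\ggo$ is semisimple.

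Let $\qg=\mg\oplus\ag_0\oplus\ngo$ be the Langlands decomposition. For $V\in\cg\cap(\mg\oplus\ngo)$, the operator $\rho(V)$ is normal with imaginary spectrum. Hence $L_{\bar V}=0$, and $\bar V=0$ by (\ref{AX}). The proof of Theorem \ref{main} shows that $\ggo$ and $\qg$ span the same tangent spaces, so the $G_0$-orbits have dimension at most $\dim\ag_0+\dim\ngo$.

The isotropy group $K\subset G_0$ of a point $(e,b)$ is compact, so its Lie algebra lies in $\kg$ for some Cartan decomposition $\ggo=\kg\oplus\pg$. By the dimension bound, it equals $\kg$. Also $K$ is connected, as $G_0/K\simeq S$ is simply connected. Thus $X=G_0/K$ is a symmetric space of noncompact type, or a point. The group $K$ acts trivially on $B=\widetilde M/G_0$, hence on the normal space of the orbit. It therefore fixes the totally geodesic submanifold $\{e\}\times B$ pointwise. So all the $h_b$ are $G_0$-invariant metrics on $X$. Such metrics have the same Ricci tensor, and hence $h_b=-\Ric(h_b)$ does not depend on $b$. This gives the product. Isometries permute the $G_0$-orbits, so $G=\Isom(X)\times\Isom(B)$, and $\Isom(B)$ is discrete.

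Suppose that $M$ has finite volume. Put $\Gamma_1=\Gamma\cap\Isom(X)$ and $\Gamma_2=\Gamma\cap\Isom(B)$. Choose a ball $O\subset B$ disjoint from all its nontrivial $\Isom(B)$-translates. Then $X/\Gamma_1\times O$ embeds in $M$, so $\Gamma_1$ is a lattice. By the Borel density theorem, its normalizer in $\Isom(X)$ is discrete, and so contains $\Gamma_1$ with finite index. The projection of $\Gamma$ to $\Isom(X)$ lies in this normalizer. Therefore the preimage of $\Gamma_1$, which is $\Gamma_1\times\Gamma_2$, has finite index in $\Gamma$.
\end{proof}

Finally, we show that the family $h$ in Theorem \ref{main} can be nonconstant (compare \cite{LT}).

\begin{example}\label{example}
Let $\varphi:\Sigma\to\Sigma'$ be a holomorphic branched covering of closed Riemann surfaces of genus at least $2$, having local degree at least $3$ at some point. Let $g_0$ and $g_0'$ be their metrics of curvature $-1$, and write $\varphi^*g_0'=fg_0$. The equation
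$$
\Delta_{g_0}v=e^{2v}-1-\unm f
$$
has a solution, since $0$ is a subsolution and large constants are supersolutions. Let $B$ be the universal cover of $(\Sigma,e^{2v}g_0)$. Its curvature is $-1+\unm fe^{-2v}$.

Take $\sg=\RR A\oplus\RR^2$ with $\ad A|_{\RR^2}=I/\sqrt2$ and $|A|=1$. The map $\varphi$ lifts to a harmonic map $h$ from $B$ to $\mathrm{SL}_2(\RR)/\mathrm{SO}(2)$, the space of inner products of determinant one on $\RR^2$. We have $\tr L_XL_Y=\unm fg_0(X,Y)$, so (S1)--(S3) hold. The resulting Einstein manifold $M=S\times B$ is diffeomorphic to $\RR^5$. Its isometry group is cocompact, as it contains $S$ and lifts of all deck transformations of $B$.

At a point of local degree at least $3$, the map $h$ is constant to second order, so the curvature tensor of $M$ is that of the Einstein product $\mathbb H^3\times\mathbb H^2$. If $M$ were homogeneous, this would hold everywhere. On an Einstein manifold, $\unm\Delta|\Rm|^2-|\nabla\Rm|^2$ is a universal polynomial in $\Rm$ (Lichnerowicz's formula), so $M$ would be symmetric. That is impossible, because the totally geodesic surface $B$ has nonconstant curvature. By Theorem \ref{main}, all orbits of $\Isom(M)_0$ have the same dimension, and dimension $4$ would give a line field on $\Sigma$. So the orbits are the leaves $S\times\{b\}$. They are not totally geodesic, since $L\neq0$, and hence they do not split off.
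\end{example}

\begin{thebibliography}{MMM}

\bibitem[BGL]{BGL} {\sc D. Bakry, I. Gentil, M. Ledoux}, Analysis and geometry of Markov diffusion operators, {\it Grundlehren Math. Wiss.} {\bf 348} (2014), Springer.

\bibitem[Bs]{Bss} {\sc A. Besse}, Einstein manifolds, {\it Ergeb. Math.} {\bf 10} (1987), Springer.

\bibitem[BL1]{BL1} {\sc C. B\"ohm, R. Lafuente}, Immortal homogeneous Ricci flows, {\it Invent. Math.} {\bf 212} (2018), 461--529.

\bibitem[BL2]{BL2} \bysame, Non-compact Einstein manifolds with symmetry, {\it J. Amer. Math. Soc.} {\bf 36} (2023), 591--651.

\bibitem[BL3]{BL3} \bysame, Non-compact Einstein manifolds with unimodular isometry group, {\it J. Eur. Math. Soc.} (2025), doi:10.4171/JEMS/1654.

\bibitem[CY]{CY} {\sc S.Y. Cheng, S.-T. Yau}, Differential equations on Riemannian manifolds and their geometric applications, {\it Comm. Pure Appl. Math.} {\bf 28} (1975), 333--354.

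\bibitem[FW]{FW} {\sc B. Farb, S. Weinberger}, Isometries, rigidity and universal covers, {\it Ann. of Math.} {\bf 168} (2008), 915--940.

\bibitem[F]{Frn} {\sc S. Frankel}, Locally symmetric and rigid factors for complex manifolds via harmonic maps, {\it Ann. of Math.} {\bf 141} (1995), 285--300.

\bibitem[G]{Grg} {\sc A. Grigor'yan}, Analytic and geometric background of recurrence and non-explosion of the Brownian motion on Riemannian manifolds, {\it Bull. Amer. Math. Soc.} {\bf 36} (1999), 135--249.

\bibitem[H]{Hbr} {\sc J. Heber}, Noncompact homogeneous Einstein spaces, {\it Invent. Math.} {\bf 133} (1998), 279--352.

\bibitem[K]{Knp} {\sc A. Knapp}, Lie groups beyond an introduction, second edition, {\it Progr. Math.} {\bf 140} (2002), Birkh\"auser.

\bibitem[LT]{LT} {\sc R. Lafuente, A. Thompson}, Expanding Ricci solitons and Higgs bundles, preprint 2025, {\it arXiv:} 2506.11362.

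\bibitem[L]{Lrt} {\sc J. Lauret}, Einstein solvmanifolds are standard, {\it Ann. of Math.} {\bf 172} (2010), 1859--1877 ({\it arXiv:} math.DG/0703472).

\bibitem[Lo]{Ltt} {\sc J. Lott}, On the long-time behavior of type-III Ricci flow solutions, {\it Math. Ann.} {\bf 339} (2007), 627--666.

\bibitem[MW]{MW} {\sc M. Martinez Wagner}, A splitting theorem for Einstein manifolds with symmetries, preprint 2026, {\it arXiv:} 2611.09257.

\bibitem[N]{Ndl} {\sc A. Nadel}, Semisimplicity of the group of biholomorphisms of the universal covering of a compact complex manifold with ample canonical bundle, {\it Ann. of Math.} {\bf 132} (1990), 193--211.

\bibitem[Y]{Yau} {\sc S.-T. Yau}, Harmonic functions on complete Riemannian manifolds, {\it Comm. Pure Appl. Math.} {\bf 28} (1975), 201--228.

\end{thebibliography}
\end{document}
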